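\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A multilinear large sieve on ${\rm GL}(n)$: the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large sieve inequality for cusp forms on $\GL(n)$ of level $N$ with a fixed supercuspidal component at one prime. It is of optimal strength for products of short Dirichlet polynomials with arbitrary coefficients whose total length is at most $N^{n-1-\eps}$, essentially the size of the family. Such bounds were known up to length $N$. We deduce large value estimates of the strength of the density hypothesis, amplified moments of $L$-functions up to the convexity barrier, and a theorem of Linnik type.
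\end{abstract}

\maketitle

\section{Introduction}

A family of harmonics should behave like an orthogonal system on all integers up to the size of the family. For Dirichlet characters this is the classical large sieve, and for $\GL(2)$ it is a theorem of Deshouillers and Iwaniec \cite{DI}. In higher rank the known range is much shorter. The group $\Gamma_0(N)$ has index $N^{n-1+o(1)}$ in ${\rm SL}_n(\Z)$, so one would like to treat Dirichlet polynomials of length $X \leq N^{n-1}$ without loss. Venkatesh \cite{Ve} reached $X \leq N^{1/(2n-2)}$. Using the Kuznetsov formula, Blomer, Buttcane and Maga \cite{BBM} reached $X \leq N^{3/4}$ for $n=3$, and Blomer \cite{Bl} reached $X \ll N$ for every $n$; see also \cite{BT}. The duality method \cite{DK, TZ, PT} is sharp only for polynomials far longer than the family. Some caution is in order, since the ideal inequality is false in several related families \cite{IL, BB}.

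In many applications, however, the long polynomial is a product of short ones. We show that for such products the whole range $X \leq N^{n-1-\eps}$ is available in every rank, under one local condition.

Fix $n \geq 2$, a prime $\ell$, a supercuspidal representation $\sigma$ of ${\rm PGL}_n(\Q_\ell)$ and a compact set $\Omega \subseteq \mathfrak{a}_{\mathbb{C}}^{\ast}$. For $\ell \nmid N$ let $\F(N)$ be the set of cuspidal automorphic representations $\pi$ of ${\rm PGL}_n(\A)$ such that $\pi_\ell \cong \sigma$, the prime-to-$\ell$ part of the conductor is $N$, and $\pi_\infty$ is spherical with spectral parameter $\mu_\pi \in \Omega$. A \emph{Dirichlet polynomial of length $L \geq 1$} is an expression
$$D(\pi) = \sum_{\substack{m \leq L\\ (m, N\ell) = 1}} \alpha(m) \lambda_\pi(m), \qquad \text{and we put} \quad \|D\|^2 = \sum_m |\alpha(m)|^2.$$
Implied constants may depend on $n$, $\sigma$, $\Omega$ and $\eps$. In proofs the value of $\eps > 0$ may change from line to line. Throughout we write
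$$\beta = \tfrac12 (n-1)(n-2).$$
The results fall into three groups.

\subsection{A large sieve for products}

\begin{theorem}\label{main}
Let $r \geq 0$ and $\eps > 0$. Let $D_0, \ldots, D_r$ be Dirichlet polynomials of lengths $L_0, \ldots, L_r$ with $L_0 \leq N^{1-\eps}$, and put $X_j = L_0 \cdots L_j$. Then
$$\sum_{\pi \in \F(N)} |D_0(\pi) \cdots D_r(\pi)|^2 \ll_{r} (NX_r)^{\eps} \Bigl(N^{n-1} + \max_{1 \leq j \leq r} X_j L_j^{\beta}\Bigr) \prod_{j=0}^r \|D_j\|^2.$$
\end{theorem}

If $L_1, \ldots, L_r$ are small powers of $N$, the factor in parentheses is essentially $N^{n-1} + X_r$, the size of the family plus the length of the sum. The coefficients are arbitrary, and so is the factorization of $N$. The theorem expresses cancellation between different Hecke eigenvalues, so it does not follow from the Ramanujan conjecture.

For $n=2$ we have $\beta = 0$ and recover the classical inequality. For $n=3$ and a single polynomial of length $X$ we obtain $N^2 + X^2$, in place of the bound $N^2 + N^{1/2}X^2$ of \cite[Theorem 3]{BBM}.

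\subsection{Large values and moments of $L$-functions}

The first consequence concerns the value distribution of one short polynomial.

\begin{theorem}\label{thm2}
Let $D$ be a Dirichlet polynomial of length $L$. For every $k \in \mathbb{N}$,
$$\sum_{\pi \in \F(N)} |D(\pi)|^{2k} \ll_k (NL)^{\eps} (N^{n-1} + L^{k+\beta}) \|D\|^{2k}.$$
If $N^{\eps} \leq L \leq N^{n-1}$ and $0 \leq \theta \leq 1/2$, then
$$\#\{\pi \in \F(N) : |D(\pi)| > L^{\theta} \|D\|\} \ll N^{(n-1)(1-2\theta) + \eps} L^{\beta+1}.$$
\end{theorem}

For short polynomials this is the exponent of the density hypothesis, for every $\theta$. It interpolates linearly between the whole family and $N^{\eps}$. A large sieve of length $N$ leads to the exponent $n-1-2\theta$, so the saving is multiplied by $n-1$. The Rankin--Selberg method of \cite{LP, PT} saves a power only for $\theta > 1/4$.

Partial sums of $L$-functions may be included among the factors.

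\begin{theorem}\label{thm3}
Let $k \geq 0$ be an integer and $D$ a Dirichlet polynomial of length $L$. If $L^{k+\beta} \leq N^{n-3/2}$, then
$$\sum_{\pi \in \F(N)} |L(1/2, \pi)|^2 |D(\pi)|^{2k} \ll_k N^{n-1+\eps} \|D\|^{2k}.$$
If $n=3$ and $L^{k+1} \leq N^{1/2}$, the same bound holds with $|L(1/2,\pi)|^6$ in place of $|L(1/2,\pi)|^2$.
\end{theorem}

The second statement is an amplified version of the sixth moment bound \cite[Theorem 1]{BBM} for the present family, and it needs no character twist. For short $D$ both statements reach the convexity barrier. Indeed, if $|D(\pi)|^2$ is as large as $L\|D\|^2$, dropping all but one term essentially returns the bound $N^{1/4}$.

\subsection{Hecke eigenvalues at small primes}

The automorphic large sieve of Duke and Kowalski \cite{DK} was designed for a question of Linnik: how many forms can share their first few Hecke eigenvalues?

\begin{theorem}\label{thm4}
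Let $A > 1$, $\delta > 0$, $N \geq 3$ and $y = (\log N)^A$. Let $x_p$ be complex numbers such that $|x_p| \geq \delta$ for at least $\delta y/\log y$ primes $p \leq y$. Then
$$\#\{\pi \in \F(N) : \lambda_\pi(p) = x_p \text{ for all } p \leq y,\ p \nmid N\ell\} \ll_{A, \delta} N^{(n-1)/A + \eps}.$$
\end{theorem}

As in the Kuznetsov formula, we start from the norm of a Poincar\'e series, but we do not expand it into Kloosterman sums. Away from the cusps only a few cosets of the mirabolic subgroup overlap, and lattice point counting suffices. For $n=2$ this is a familiar argument, cf.\ \cite{Iw}. In the cusps of higher rank the overlaps are too numerous. The main point is Theorem \ref{cusp}: there a short linear combination of Hecke operators has essentially the $\ell^2$-norm of its coefficients as operator norm. We can therefore insert the factors $D_j$ one at a time.

The proof of Theorem \ref{cusp} uses an iterated Fourier expansion in the manner of Piatetski-Shapiro and Shalika \cite{Sh}, started at an arbitrary maximal parabolic subgroup. Controlling mass in a cusp through the Hecke action on Fourier coefficients is an idea from work on escape of mass \cite{So, dFS}. The use of a supercuspidal place goes back to the simple trace formula of Deligne and Kazhdan; for Poincar\'e series see \cite{PSP}.

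We state what is not achieved. The condition at $\ell$ is used in an essential way, and we have not been able to remove it. We make no claim for general sequences of length $N^{n-1}$. We also do not pass the convexity barrier, so no subconvex bound in the level aspect follows.

\section{Poincar\'e series}

Let $G = \GL_n$, with centre $Z$, and let $[G] = Z(\A)G(\Q) \backslash G(\A)$. Let $K$ be the product of ${\rm O}(n)$ and the groups $K_p = \GL_n(\Z_p)$. Each $K_p$ has volume one, discrete groups carry the counting measure, and $V(\Q)\backslash V(\A)$ has volume one for unipotent $V$. Let $\psi$ be the standard character of $\Q \backslash \A$. We use the same letter for the corresponding generic character of the upper triangular unipotent group $U_0$. Let $K(q)$ be the principal congruence subgroup of $\GL_n(\widehat{\Z})$, and $K_0(N)$ the subgroup with last row congruent to $(0, \ldots, 0, \ast)$ modulo $N$.

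Vectors are rows. To $g \in G(\A)$ we attach the lattice
$$\Lambda(g) = \{x g_\infty : x \in \Q^n,\ x g_{\rm fin} \in \widehat{\Z}^n\} \subseteq \R^n.$$
Its homothety class depends only on the image of $g$ in $[G]$. We scale it to covolume one, except when we regard it as a sublattice of another lattice. Its successive minima are $\kappa_1(g) \leq \ldots \leq \kappa_n(g)$. A Euclidean lattice is \emph{$H$-bounded} if all its successive minima lie in $[1/H, H]$. For $R \geq 1$ put
$$\mathfrak{B}(R) = \{g \in [G] : \kappa_{k+1}(g) \leq R\, \kappa_k(g) \text{ for } 1 \leq k < n\}.$$

On functions that are right $K_p$-invariant for all $p \mid m$ we define
$$T(m)\phi(g) = m^{-(n-1)/2} \sum_h \phi(gh^{-1}).$$
Here $h$ runs through the elements of $\prod_{p \mid m} {\rm Mat}_n(\Z_p)$ with $|\det h| = 1/m$, modulo $\prod_{p \mid m} K_p$ on the left. Thus $\Lambda(gh^{-1})$ runs through the sublattices of index $m$ in $\Lambda(g)$. The eigenvalue of $T(m)$ on $\pi$ is $\overline{\lambda_\pi(m)}$. We let a Dirichlet polynomial $D$ act as the operator $\sum \overline{\alpha(m)}\, T(m)$, whose eigenvalue is $\overline{D(\pi)}$.

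Fix a smooth unit vector $v \in \sigma$. Let $E$ be right convolution on ${\rm PGL}_n(\Q_\ell)$ with $e(h) = d_\sigma \overline{\langle \sigma(h)v, v\rangle}$, where $d_\sigma$ is the formal degree. Then $Ev = v$. Since $\sigma$ is supercuspidal, $e$ has compact support, and its integral over any two-sided translate of the unipotent radical $V$ of a proper parabolic subgroup vanishes. Hence $E$ annihilates every left $V(\Q_\ell)$-invariant function. As $E$ commutes with taking constant terms, we have
\begin{equation}\label{const}
\int_{V(\Q) \backslash V(\A)} E\phi(ug)\, du = 0
\end{equation}
for every continuous left $V(\Q)$-invariant function $\phi$.

We now define a function
$$f = [\GL_n(\widehat{\Z}) : K_0(N)]^{1/2} \prod_{p \leq \infty} f_p$$
satisfying $f(zug) = \psi(u) f(g)$ for $z \in Z(\A)$ and $u \in U_0(\A)$. For finite $p \neq \ell$, the function $f_p$ is supported on $ZU_0K_0(N)_p$ and equals $1$ on $K_0(N)_p$. We let $f_\ell$ be the Whittaker function of $v$, which has compact support modulo $ZU_0$. Finally $f_\infty$ is a fixed smooth function with compact support modulo $ZU_0$. Then $\|f\| \ll 1$ in $L^2(Z(\A)U_0(\A)\backslash G(\A), \psi)$. For $\phi$ with the same equivariance as $f$ and compact support modulo $Z(\A)U_0(\A)$ put
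$$\PP_\phi(g) = \sum_{\gamma \in Z(\Q)U_0(\Q) \backslash G(\Q)} \phi(\gamma g).$$
The map $\phi \mapsto \PP_\phi$ commutes with right translations. In particular $E\PP_f = \PP_f$.

\begin{lemma}\label{spectral}
There is a finite set of functions $f_\infty$, depending only on $n$ and $\Omega$, such that for all Dirichlet polynomials $D_0, \ldots, D_r$,
$$\sum_{\pi \in \F(N)} |D_0(\pi) \cdots D_r(\pi)|^2 \ll N^{n-1+\eps} \sum_{f_\infty} \|D_0 \cdots D_r \PP_f\|^2.$$
\end{lemma}

\textbf{Proof.} We follow \cite[Sections 2 and 3]{BBM}. The completed spherical Whittaker function $W_\mu$ is continuous in $\mu$ and never identically zero. By compactness there are finitely many $f_\infty$ with $\sum |\langle f_\infty, W_\mu\rangle|^2 \gg 1$ for all $\mu \in \Omega$.

For $\pi \in \F(N)$ let $\varpi \in \pi$ have the Whittaker function $W_{\mu_\pi} f_\ell \prod_{p \neq \ell} W_p$, where $W_p$ is the newvector \cite{JPSS} with $W_p(1) = 1$. Unfolding gives
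$$\sum_{f_\infty} |\langle \PP_f, \varpi\rangle|^2 \gg [\GL_n(\widehat{\Z}) : K_0(N)]^{-1} \gg N^{1-n-\eps}.$$
By Rankin--Selberg theory \cite{JS}, $\|\varpi\|^2$ is the residue of $L(s, \pi \times \tilde{\pi})$ at $s=1$ times local factors at $\infty$ and at $p \mid N\ell$. Each of these factors is $O(1)$, by the explicit formula for $W_p$ on the torus \cite{Ma} and the known bounds towards the Ramanujan conjecture \cite{MS}. The residue is $O(N^{\eps})$ by \cite[Theorem 2]{Li}. Hence $\|\varpi\|^2 \ll N^{\eps}$, and the lemma follows from Bessel's inequality.\\

The next lemma treats the regions with few overlaps. It holds for any $f_\infty$ as above, in particular for derivatives of the functions in Lemma \ref{spectral}. Let $b = {\rm diag}(N, \ldots, N, 1) \in \prod_{p \mid N} G(\Q_p)$.

\begin{lemma}\label{overlap}
Let $\phi$ be a linear combination of functions $T(m_0) \cdots T(m_j) f$ with $m_0 \cdots m_j \leq X$ coprime to $N\ell$.\\
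{\rm (a)} If $X \leq cN$ for a sufficiently small constant $c > 0$, then $\|\PP_\phi\| = \|\phi\|$.\\
{\rm (b)} For all $X, R \geq 1$ we have
$$\int_{\mathfrak{B}(R)} |\PP_\phi(gb)|^2\, dg \ll \Bigl(1 + \frac{XR^{\beta}}{N^{n-1}}\Bigr) \|\phi\|^2.$$
\end{lemma}

\textbf{Proof.} Let $Q$ be the stabilizer of $e_n = (0, \ldots, 0, 1)$, and write
$$F(g) = \sum_{\gamma \in U_0(\Q) \backslash Q(\Q)} \phi(\gamma g), \qquad \PP_\phi(g) = \sum_{\gamma \in Z(\Q)Q(\Q) \backslash G(\Q)} F(\gamma g).$$
The $\psi$-Whittaker coefficient of $F$ is $\phi$, by orthogonality of characters in one column after another. Unfolding therefore gives
\begin{equation}\label{mira}
\int_{Z(\A)Q(\Q) \backslash G(\A)} |F|^2 = \|\phi\|^2.
\end{equation}
The cosets $\gamma$ in the second sum correspond to the lines $\Q e_n\gamma$, hence to the pairs $\pm w$ of primitive vectors of $\Lambda(g)$. If $F(\gamma g) \neq 0$, we can choose the representative $\gamma$ so that $f(\gamma g h^{-1}) \neq 0$, where $h$ is integral, trivial at $N\ell\infty$, and $|\det h| = 1/m$ with $m \leq X$.

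(a) Suppose $F(\gamma g) \neq 0$, and consider the complete flag given by the rows of $\gamma$. By the support of $f$, all graded pieces of the sublattice $\Lambda(gh^{-1}) \subseteq \Lambda(g)$ have length $\asymp m^{1/n}$. Those of $\Lambda(g)$ are shorter by a factor between $1$ and $m$. Hence $|w| \ll X^{1/n}$, and every non-zero vector of $\Lambda(g)/\Z w$ has length $\gg X^{1/n - 1}$.

Let $w' \neq \pm w$ belong to a second non-zero term. At each $p \mid N$ both vectors have coordinates congruent to $(0, \ldots, 0, \text{unit})$ modulo $N$, so $w' \in \Z w + N\Lambda(g)$. Thus
$$NX^{1/n-1} \ll |w'| \ll X^{1/n},$$
which is impossible for small $c$. So at most one term is non-zero, and (a) follows from \eqref{mira}.

(b) Suppose $F(\gamma g b) \neq 0$. The length of $w$ is $\|e_n \gamma g\|\, |\det g|^{-1/n}$, where $\|\cdot\|$ is the product of the standard local norms. For $k \in K_0(N)$ the vector $e_n k b^{-1}$ is primitive, while $|\det b^{-1}| = N^{n-1}$. Since $h$ is integral and $f(\gamma g h^{-1} b) \neq 0$, we obtain
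$$|w| \leq \rho, \qquad \rho^n \ll X N^{1-n}.$$
If $\rho < \kappa_2$, there is at most one such pair $\pm w$. Otherwise their number is
$$\ll \prod_i \Bigl(1 + \frac{\rho}{\kappa_i}\Bigr) \ll \frac{\rho^n}{\kappa_1 \kappa_2^{n-1}} \ll \rho^n R^{\beta},$$
because $1 \ll \kappa_1 \cdots \kappa_n \leq \kappa_1 \kappa_2^{n-1} R^{\beta}$ on $\mathfrak{B}(R)$. Now apply the Cauchy--Schwarz inequality and \eqref{mira}.

\section{Hecke operators and Fourier coefficients}

A \emph{chain} consists of a composition $n = d_1 + \ldots + d_t$ into positive parts, an index $1 \leq s < t$ with
\begin{equation}\label{unimodal}
d_1 \leq \ldots \leq d_s = d_{s+1} \geq \ldots \geq d_t,
\end{equation}
and rational $d_{i+1} \times d_i$ matrices $\xi_i$ of maximal rank, for $1 \leq i < t$. We denote it by $\xi$. Let $MU$ be the block upper triangular parabolic subgroup of this type, with $M = \prod \GL_{d_i}$. Define the character
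$$\psi_\xi(u) = \psi\Bigl(\sum_i {\rm tr}(\xi_i u_{i,i+1})\Bigr)$$
of $U(\A)$, and its stabilizer
$$S = \{\gamma \in M : \gamma_{i+1}\xi_i = \xi_i\gamma_i \text{ for all } i\}.$$
Let $q \in \mathbb{N}$. We write $\mathcal{H}_\xi$ for the space of functions in $L^2(Z(\A)S(\Q)U(\A) \backslash G(\A), \psi_\xi)$ that are right $K_p$-invariant for all $p \nmid q$.

For $g = uak$ with $u \in U(\A)$, $a \in M(\A)$, $k \in K$ put
$$\eta_i = \eta_i(a) = a_{i+1}^{-1} \xi_i a_i.$$
Let $c(\eta_i)$ be the largest positive integer coprime to $q$ that divides all maximal minors of $\eta_i$ at each prime dividing it, and put
$$C(g) = \prod_{i=1}^{t-1} c(\eta_i) \in \mathbb{N}.$$
This is independent of the decomposition of $g$ and left invariant under $Z(\A)S(\Q)U(\A)$. For $n=2$ it is the part coprime to $q$ of the index of a Fourier coefficient.

\begin{lemma}\label{chain}
Let $D$ be a Dirichlet polynomial of length $L$ supported on integers coprime to $q$. For $\Phi \in \mathcal{H}_\xi$ we have
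$$\|D\Phi\|^2 \ll L^{\eps} \|D\|^2 \int C^{\eps} |\Phi|^2.$$
\end{lemma}

\textbf{Proof.} Write $d_{<i}$ and $d_{>i}$ for the sums of the $d_j$ over $j < i$ and over $j > i$, and let $\delta(a) = \prod |\det a_i|^{d_{>i} - d_{<i}}$. Put
$$\tilde{\Phi}(a, k) = \delta(a)^{-1/2} |\Phi(ak)|.$$
Then $\|\Phi\|$ is the $L^2$-norm of $\tilde{\Phi}$ on $(Z(\A)S(\Q) \backslash M(\A)) \times K$. We may take $k$ to be trivial at all $p \nmid q$, and we suppress it from the notation.

The matrices $h$ in the definition of $T(m)$ may be taken block upper triangular. The diagonal blocks $h_i$ then run through the analogous representatives for $\GL_{d_i}$, with $|\det h_i| = 1/m_i$ and $m_1 \cdots m_t = m$. For given $h_0 = {\rm diag}(h_1, \ldots, h_t)$ there are $\prod m_i^{d_{<i}}$ cosets. Summing over them amounts to multiplying by this number and averaging over all integral off-diagonal blocks $x_{ij}$. Since $h = h_0 u$ with $u_{ij} = h_i^{-1} x_{ij}$, we have
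$$\Phi(ah^{-1}) = \psi\Bigl(-\sum_i {\rm tr}(\eta_i h_i^{-1} x_{i,i+1})\Bigr) \Phi(ah_0^{-1}).$$
The average vanishes unless every $\zeta_i := \eta_i h_i^{-1}$ is integral at the primes dividing $m$. In that case we use
$$\eta_i(a) = \zeta_i h_i, \qquad \eta_i(ah_0^{-1}) = h_{i+1} \zeta_i.$$
By \eqref{unimodal}, for $i \leq s$ the maximal minors of $\zeta_i h_i$ are multiples of $\det h_i$. For $i \geq s$ those of $h_{i+1}\zeta_i$ are multiples of $\det h_{i+1}$. Hence
$$m' := m_1 \cdots m_s \ \text{ divides } C(a), \qquad m'' := m_{s+1} \cdots m_t \ \text{ divides } C(ah_0^{-1}).$$
It is essential that $m'm'' = m$. This is due to the square matrix $\xi_s$, which serves on both sides.

Let $T_i(m_i)$ be the normalized Hecke operator of the factor $\GL_{d_i}$ of $M$. The total exponent of $m_i$ arising from the normalization of $T(m)$, the number of cosets and $\delta^{1/2}$ is
$$-\frac{n-1}{2} + d_{<i} + \frac{d_{>i} - d_{<i}}{2} = -\frac{d_i - 1}{2}.$$
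We have therefore proved the pointwise inequality
\begin{equation}\label{pointwise}
\widetilde{T(m)\Phi} \leq \sum_{m'm'' = m} \mathbf{1}_{m' \mid C} \cdot \mathcal{T}(m', m'') \bigl(\mathbf{1}_{m'' \mid C}\, \tilde{\Phi}\bigr),
\end{equation}
where $\mathcal{T}(m', m'')$ is the sum of $T_1(m_1) \cdots T_t(m_t)$ over all factorizations $m' = m_1 \cdots m_s$ and $m'' = m_{s+1} \cdots m_t$.

We claim that
\begin{equation}\label{tempered}
\|\mathcal{T}(m', m'')\| \ll (m'm'')^{\eps}.
\end{equation}
For $\gamma \in S$, the block $\gamma_i$ is determined by $\gamma_{i+1}$ if $i \leq s$, and by $\gamma_{i-1}$ if $i > s$. So for every $i$, the group $Z(\A)S(\Q)$ projects isomorphically onto a closed subgroup of $\prod_{j \neq i} \GL_{d_j}(\A)$. Choosing a fundamental domain for this subgroup shows that $L^2(Z(\A)S(\Q) \backslash M(\A))$ is a multiple of the regular representation of $\GL_{d_i}(\A)$. The regular representation is tempered, so $\|T_i(m_i)\| \leq \tau_{d_i}(m_i)$. This proves \eqref{tempered}.

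Since $h_i$ and $mh_i^{-1}$ are integral, we also have
\begin{equation}\label{compare}
C(a) \leq m^{n^2} C(ah_0^{-1}).
\end{equation}
Now sum \eqref{pointwise} against $|\alpha(m)|$. Apply the Cauchy--Schwarz inequality first to the divisors $m'$ of $C(a)$, and then to $m''$. By \eqref{compare} the resulting factor $\tau(C(a))$ can be moved inside $\mathcal{T}$. We obtain
$$\bigl(\widetilde{D\Phi}\bigr)^2 \ll L^{\eps} \sum_{m' \leq L} \Bigl(\sum_{m''} |\alpha(m'm'')|^2\Bigr) \sum_{m'' \leq L} \Bigl(\mathcal{T}(m', m'') \bigl(\mathbf{1}_{m'' \mid C}\, C^{\eps} \tilde{\Phi}\bigr)\Bigr)^2,$$
with all variables coprime to $q$. We integrate and use \eqref{tempered}. The last sum over $m''$ then produces a factor $\tau(C) \ll C^{\eps}$, and the remaining sums are $\sum_m \tau(m) |\alpha(m)|^2 \ll L^{\eps} \|D\|^2$. This proves the lemma.\\

We next show that chains account for the whole norm of a function without constant terms. For $1 \leq k < n$ let $W \subseteq \Q^n$ be the span of the last $k$ basis vectors. Its stabilizer $P$ is the standard parabolic subgroup of type $(n-k, k)$. Put $[G]_P = Z(\A)P(\Q) \backslash G(\A)$. For a function $\phi$ on $[G]_P$ and a chain with $d_1 + \ldots + d_s = n-k$ put
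$$\phi_\xi(g) = \int_{U(\Q) \backslash U(\A)} \phi(ug) \overline{\psi_\xi(u)}\, du.$$

\begin{lemma}\label{parseval}
Let $\phi \in L^2([G]_P)$ be smooth, with vanishing constant term along every standard maximal parabolic subgroup of $G$. Then
$$\|\phi\|^2 = \sum_\xi \|\phi_\xi\|^2,$$
where the sum runs over all chains with $d_1 + \ldots + d_s = n-k$, modulo the action of $M(\Q)$.
\end{lemma}

\textbf{Proof.} Define a \emph{partial chain} in the same way as a chain, but with a composition $(e, d_1, \ldots, d_t, e')$ whose outer blocks $e, e' \geq 0$ carry no matrices. Let $U$ be the unipotent radical for this composition, and let $V \subseteq U$ be the one for $(e + d_1, d_2, \ldots, d_{t-1}, d_t + e')$. Let $\phi^V_\xi$ be the Fourier coefficient of $\phi$ along $V$ with respect to $\psi_\xi$. It is left invariant under
$$\Gamma = \bigl(\GL_e(\Q) \times S(\Q) \times \GL_{e'}(\Q)\bigr) \ltimes U(\Q).$$
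Let $I(\xi)$ be the integral of $|\phi_\xi^V|^2$ over $Z(\A)\Gamma \backslash G(\A)$. If $e = e' = 0$, then $I(\xi) = \|\phi_\xi\|^2$.

Apply Parseval's identity along the abelian unipotent radical of $P$. The trivial character does not contribute. The characters of rank $d \geq 1$ form one $P(\Q)$-orbit. It is represented by a partial chain of type $(n-k-d, d, d, k-d)$, with stabilizer $\Gamma$. Unfolding the orbits, we see that $\|\phi\|^2$ is the sum of the corresponding $I(\xi)$.

Now let $\xi$ be any partial chain with $e > 0$. Let $Y \cong {\rm Mat}_{e \times d_1}$ be the block of $U$ joining the first two parts. It normalizes $V$ and preserves $\psi_\xi$, and $\Gamma$ normalizes $YV$. Apply Parseval's identity to $y \mapsto \phi_\xi^V(yg)$ on $Y(\Q) \backslash Y(\A)$. The characters are indexed by $\xi_0 \in {\rm Mat}_{d_1 \times e}(\Q)$.

The term $\xi_0 = 0$ factors through the constant term of $\phi$ of type $(e, n-e)$, so it vanishes. A matrix $\xi_0$ of rank $d_0 \geq 1$ is $\GL_e(\Q)$-equivalent to $(0, \xi_0')$, where $\xi_0'$ has size $d_1 \times d_0$ and rank $d_0 \leq d_1$. This defines a partial chain of type $(e - d_0, d_0, d_1, \ldots, d_t, e')$. Its group $V$ is the present $YV$, and its group $\Gamma$ is the stabilizer of $(0, \xi_0')$ in the present $\Gamma$. Unfolding the $\Gamma$-orbits expresses $I(\xi)$ as the sum of the $I(\xi')$ over all these extensions $\xi'$, up to equivalence.

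If $e' > 0$, the same step at the other end appends a matrix of size $d_{t+1} \times d_t$ and rank $d_{t+1} \leq d_t$. After at most $n$ steps we have $e = e' = 0$, and every class of chains has occurred once.

\section{Hecke operators in the cusps}

Write $\|\nabla \phi\|^2 = \sum \|Y\phi\|^2$, where $Y$ runs through an orthonormal basis of ${\rm Mat}_n(\R)$ acting by right differentiation. Fix $c_\ell \geq 1$ such that $v$ is fixed by the principal congruence subgroup of level $\ell^{c_\ell}$, and put $q = N\ell^{c_\ell}$.

\begin{theorem}\label{cusp}
There is a constant $c_1 \geq 1$, depending only on $n$ and $v$, with the following property. Let $D$ be a Dirichlet polynomial of length $L$, and let $H \geq \max(q, L)$. Let $u$ be a smooth right $K(q)$-invariant function on $[G]$ with $Eu = u$, such that $\Lambda(g)$ is $H$-bounded on the support of $u$. Then for every $A > 0$,
$$\int_{[G] \setminus \mathfrak{B}(c_1 L)} |Du|^2 \ll_A \|D\|^2 \bigl(H^{\eps} \|u\|^2 + H^{-A} \|\nabla u\|^2\bigr).$$
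\end{theorem}

We first check that the integer $C$ has polynomial size. Let $\|\eta\|$ be the Euclidean norm of the archimedean component of $(\eta_1, \ldots, \eta_{t-1})$. By $\Lambda(g) \cap W$ we mean $\Lambda(g) \cap Wg_\infty$, and similarly for other rational subspaces.

\begin{lemma}\label{size}
Let $H \geq q$. Let $\phi$ be a smooth right $K(q)$-invariant function on $[G]_P$, on whose support $\Lambda(g) \cap W$ and $\Lambda(g)/(\Lambda(g) \cap W)$ are $H$-bounded. Then on the support of $\phi_\xi$ we have
$$C \leq (H(1 + \|\eta\|))^{O(1)}.$$
\end{lemma}

\textbf{Proof.} Call a lattice \emph{bounded} if it is $(H(1+\|\eta\|))^{O(1)}$-bounded, and use the same word for numbers and linear maps of at most this size. A bounded homomorphism between bounded lattices is given in reduced bases by an integer matrix with bounded entries. By Cramer's rule, its kernel and the saturation of its image are spanned over $\Q$ by bounded vectors. By Minkowski's second theorem these two lattices and the corresponding quotients are again bounded.

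Suppose $\phi_\xi(ak) \neq 0$. Invariance under $U(\A) \cap K(q)$ shows that each $q\eta_i$ is integral at all finite places. Choose $u \in U(\A)$ with $\phi(uak) \neq 0$, and let $\Lambda = \Lambda(uak)$. Let $\Lambda^{(i)}$ be the intersection of $\Lambda$ with the span of the blocks $i, \ldots, t$, and put $\Lambda_i = \Lambda^{(i)}/\Lambda^{(i+1)}$. Up to a common scaling, $\Lambda_i$ is the lattice attached to $a_i$. Hence right multiplication by $q\eta_{i,\infty}$ is a bounded homomorphism $\Lambda_{i+1} \to \Lambda_i$. It has finite cokernel for $i \leq s$ and is injective for $i \geq s$.

By hypothesis $\Lambda^{(s+1)}$ and $\Lambda/\Lambda^{(s+1)}$ are bounded. Apply the first paragraph to
$$\Lambda^{(s+1)} \to \Lambda_{s+1} \to \Lambda_s \subseteq \Lambda/\Lambda^{(s+1)}.$$
It shows that $\Lambda^{(s+2)}$, $\Lambda_{s+1}$, $\Lambda_s$ and $\Lambda/\Lambda^{(s)}$ are bounded. Continue with the maps
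$$\Lambda_s \to \Lambda_{s-1} \subseteq \Lambda/\Lambda^{(s)}, \qquad \Lambda^{(s+2)} \to \Lambda_{s+2} \to \Lambda_{s+1},$$
and so on in both directions. We find that all $\Lambda_i$ are bounded. So each $q\eta_i$ is represented by a bounded integer matrix of maximal rank, and $c(\eta_i)$ divides a non-zero minor of this matrix.\\

\textbf{Proof of Theorem \ref{cusp}.} It suffices to fix $1 \leq k < n$ and treat the region $\kappa_{k+1} > c_1 L \kappa_k$. For $R \geq 1$ let $\mathfrak{C}(R)$ be the set of $g \in [G]_P$ with the following property: for some $\rho > 0$, the lattice $\Lambda(g) \cap W$ contains $k$ independent vectors of length at most $\rho$, and all vectors of $\Lambda(g)$ outside $W$ are longer than $R\rho$.

On this set $W$ is the span of the vectors of length at most $\kappa_k$. Hence the projection to $[G]$ maps $\mathfrak{C}(R)$ bijectively onto $\{\kappa_{k+1} > R\kappa_k\}$, preserving the measure. Passing to a sublattice of index $m \leq R$ maps $\mathfrak{C}(R)$ into $\mathfrak{C}(R/m)$. Similarly there is a constant $c_0 > 1$ such that right translation by the support of $e$, or by a fixed small symmetric neighbourhood of the identity in $G(\R)$, maps $\mathfrak{C}(R)$ into $\mathfrak{C}(R/c_0)$ for all $R \geq c_0$.

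Convolve the characteristic function of $\mathfrak{C}(c_0^3)$ with a bump function on $G(\R)$. This gives a smooth right $\GL_n(\widehat{\Z})$-invariant function $0 \leq \chi \leq 1$ with bounded derivatives. It is supported in $\mathfrak{C}(c_0^2)$ and equals $1$ on $\mathfrak{C}(c_0^4)$. Define
$$\phi = E(\chi u) \in L^2([G]_P).$$
This function is right $K(q)$-invariant, and it has the following properties.
\begin{itemize}
\item Its constant terms vanish, by \eqref{const}. This is why the supercuspidal place is needed: the cutoff $\chi$ alone would destroy cuspidality.
\item We have $\|\phi\| \ll \|u\|$ and $\|\nabla\phi\| \ll \|u\| + \|\nabla u\|$, because the support of $\chi$ injects into $[G]$.
\item On $\mathfrak{C}(c_0^5)$ we have $\phi = Eu = u$. Hence $D\phi = Du$ on $\mathfrak{C}(c_0^5 L)$.
\item On its support, $g \in \mathfrak{C}(c_0)$ and $\Lambda(g)$ is $O(H)$-bounded. Hence $\Lambda(g) \cap W$ and the quotient are $H^{O(1)}$-bounded.
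\end{itemize}
Put $c_1 = c_0^5$. The integral to be estimated is at most $\|D\phi\|^2$. Since $(D\phi)_\xi = D(\phi_\xi)$, Lemmas \ref{parseval}, \ref{chain} and \ref{size} give
\begin{equation}\label{almost}
\|D\phi\|^2 \ll H^{\eps} \|D\|^2 \sum_\xi \int (1 + \|\eta\|)^{\eps} |\phi_\xi|^2.
\end{equation}
By Lemma \ref{parseval}, the region $\|\eta\| \leq H^{A+1}$ contributes $O_A(H^{\eps} \|D\|^2 \|\phi\|^2)$.

For the remaining region, differentiate $\phi_\xi$ at $ak$ in the directions ${\rm Ad}(k_\infty)^{-1} Y$ with $Y$ in the Lie algebra of $U$. This shows that
$$\|\eta\|^2 |\phi_\xi|^2 \ll \sum_Y |(Y\phi)_\xi|^2,$$
with the sum over the full orthonormal basis. Lemma \ref{parseval} applies to each $Y\phi$. So the region $\|\eta\| > H^{A+1}$ contributes $O(H^{-A} \|D\|^2 \|\nabla\phi\|^2)$ to \eqref{almost}. This completes the proof.

\section{The large sieve}

We now prove Theorem \ref{main}. We may assume $\|D_j\| = 1$ for all $j$. Fix one of the functions $f_\infty$ from Lemma \ref{spectral}, and put
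$$f_j = D_j \cdots D_0 f, \qquad u_j(g) = \PP_{f_j}(gb), \qquad H = (qX_r)^{B},$$
where $B$ is a sufficiently large constant. Then $u_j = D_j u_{j-1}$ for $j \geq 1$. By Lemma \ref{spectral} it suffices to show that
\begin{equation}\label{goal}
\|u_r\|^2 \ll H^{\eps} \Bigl(1 + \max_{1 \leq j \leq r} \frac{X_j L_j^{\beta}}{N^{n-1}}\Bigr).
\end{equation}

\subsection{Preliminary bounds}
The functions $f_j$ lie in $\mathcal{H}_\xi$ for the chain with all $d_i = 1$ and all $\xi_i = 1$. On the support of $f$ we have $C = 1$, so by \eqref{compare} we have $C \leq X_j^{n^2}$ on the support of $f_j$. Applying Lemma \ref{chain} repeatedly, we obtain
\begin{equation}\label{fj}
\|f_j\| \ll H^{\eps}.
\end{equation}
If $N$ is large in terms of $\eps$, then $L_0 \leq cN$, and Lemma \ref{overlap}(a) gives
\begin{equation}\label{start}
\|u_0\| \ll H^{\eps}, \qquad \|\nabla \PP_f\| \ll 1.
\end{equation}
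For the finitely many remaining $N$, the length $L_0$ is bounded and \eqref{start} is trivial. Since $\|T(m)\| \leq m^{O(1)}$, it follows that $\|\nabla u_j\| \ll H$.

The function $\PP_f$ is supported on $O(1)$-bounded lattices. The Hecke operators and the translation by $b$ change these by finite indices of size at most $X_r$ and $N^{n-1}$. So $\Lambda(g)$ is $H$-bounded on the support of $u_j$. Moreover $Eu_j = u_j$. Finally, $u_j$ is right $K(q)$-invariant, since $b^{-1}K(N)b \subseteq K_0(N)$. Thus Theorem \ref{cusp} applies to each $u_j$.

\subsection{The induction}
Let $1 \leq j \leq r$. We split $[G]$ into $\mathfrak{B}(c_1 L_j)$ and its complement. On the first set we regard $u_j$ as a Poincar\'e series. Lemma \ref{overlap}(b) and \eqref{fj} give
$$\int_{\mathfrak{B}(c_1L_j)} |u_j|^2 \ll H^{\eps} \Bigl(1 + \frac{X_j L_j^{\beta}}{N^{n-1}}\Bigr).$$
On the complement we regard $u_j$ as $D_j u_{j-1}$. Theorem \ref{cusp} with $A = 2$ gives
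$$\int_{[G] \setminus \mathfrak{B}(c_1L_j)} |u_j|^2 \ll H^{\eps} \|u_{j-1}\|^2 + 1.$$
Therefore
$$\|u_j\|^2 \ll H^{\eps} \Bigl(\|u_{j-1}\|^2 + 1 + \frac{X_j L_j^{\beta}}{N^{n-1}}\Bigr).$$
Starting from \eqref{start} and iterating $r$ times, we obtain \eqref{goal}. This proves Theorem \ref{main}.

\section{Proofs of Theorems \ref{thm2} -- \ref{thm4}}

The first part of \textbf{Theorem \ref{thm2}} is Theorem \ref{main} with $D_0 = 1$ and $D_1 = \ldots = D_k = D$. For the second part choose $k \geq 1$ with $L^k \leq N^{n-1} < L^{k+1}$. Then $k \leq n/\eps$ is bounded, and the number of $\pi$ in question is
$$\ll N^{n-1+\eps} L^{\beta} L^{-2\theta k} \leq N^{(n-1)(1-2\theta)+\eps} L^{\beta+1}.$$

For \textbf{Theorem \ref{thm3}} we use the approximate functional equation \cite[Section 5.2]{IK} and Mellin inversion, as in \cite[Section 5.1]{BBM}. They give
$$L(1/2, \pi) \ll 1 + N^{\eps} \int_{|t| \leq N^{\eps}} \Bigl| \sum_{m \leq N^{1/2+\eps}} \frac{\lambda_\pi(m)}{m^{1/2+\eps+it}} \Bigr|\, dt.$$
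Write $m = m_1m_2$ with $m_1 \mid (N\ell)^{\infty}$ and $(m_2, N\ell) = 1$. By \cite{MS} we have
$$|\lambda_\pi(m_1)|\, m_1^{-1/2} \leq \tau_n(m_1)\, m_1^{-1/(n^2+1)},$$
and the sum of the right hand side over $m_1$ is $O(N^{\eps})$. By H\"older's inequality we may therefore replace $L(1/2, \pi)$ by a Dirichlet polynomial $D'$ of length $N^{1/2+\eps}$ with $\|D'\| \ll N^{\eps}$.

For the second moment, apply Theorem \ref{main} to $D', D, \ldots, D$. Then
$$X_j L_j^{\beta} \leq N^{1/2+\eps} L^{k+\beta} \leq N^{n-1+\eps}.$$
For the sixth moment with $n=3$, apply it to $D', D', D', D, \ldots, D$. Here $\beta = 1$, and every $X_jL_j$ is at most $N^{\eps} \max(N^2, N^{3/2} L^{k+1}) \leq N^{2+\eps}$.\\

Finally we prove \textbf{Theorem \ref{thm4}}. We may assume that $N$ is large. Since $A > 1$, there are $J \gg y/\log y$ primes $p \leq y$ with $p \nmid N\ell$ and $|x_p| \geq \delta$. Let $L = N^{\nu}$ with a small fixed $\nu > 0$, and put $w = \lfloor \log L/\log y \rfloor$, so that $w \leq y^{1/A}$. Let $\alpha(m) = \prod_{p \mid m} \bar{x}_p$ if $m$ is a product of $w$ distinct such primes, and $\alpha(m) = 0$ otherwise. Every $\pi$ to be counted satisfies
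$$D(\pi) = \|D\|^2 \geq \delta^{2w} \binom{J}{w} \geq \Bigl(\frac{\delta^2 J}{w}\Bigr)^w \geq L^{1 - 1/A - o(1)}.$$
Hence Theorem \ref{thm2} applies with any fixed $0 \leq \theta < \frac12(1 - 1/A)$. Taking $\theta$ close to this value and $\nu$ small gives the result.

\end{document}
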